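# Semiconjugacy or horseshoe: the Aliste-Prieto–Jäger theorem without order preservation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aliste-Prieto and Jäger proved that an invertible system preserving an ordered one-dimensional foliation is semiconjugate to a minimal translation if all its orbits have uniformly bounded deviations from that translation. We remove order preservation and invertibility, allow any monoid as time, and assume boundedness along only one orbit. Either the semiconjugacy exists or there is a rotational horseshoe, and the horseshoe is impossible when the translation number exists. We also answer the three questions at the end of their paper. As a by-product, every compact segment in a line of irrational slope without rational points is the rotation set of a torus homeomorphism.

## 1. Introduction

Let $\Omega$ be a compact metric space with a continuous flow $\varphi_s(x)=x\odot s$, whose orbits are called *leaves*. Call $u:\Omega\to\mathbb R$ *monotone* if $s\mapsto s+u(x\odot s)$ is nondecreasing for every $x$. Consider systems
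$$\Phi_t(x)=\omega_t(x)\odot\tau_t(x),\qquad \tau_{t+t'}=\tau_t\circ\Phi_{t'}+\tau_{t'},\tag{1}$$
where $\omega$ is a continuous action commuting with $\varphi$ and $\tau$ is continuous. The system is *order-preserving* if every $\tau_t$ is monotone. A number $\rho$ is *$(\varphi,\omega)$-irrational* if $T^\rho_t(x)=\omega_t(x)\odot t\rho$ is minimal. A continuous solution $\gamma$ of
$$\tau_t-t\rho=\gamma-\gamma\circ\Phi_t\tag{2}$$
gives the semiconjugacy $h(x)=x\odot\gamma(x)$ from $\Phi$ to $T^\rho$.

### Previous results

**Theorem** (Aliste-Prieto–Jäger [AJ, Theorem 1.3]). *Let time be $\mathbb Z$ or $\mathbb R$ and let $\Phi$ be order-preserving. Suppose that the translation number $\rho=\lim\tau_t(x)/t$ exists, is independent of $x$, and is $(\varphi,\omega)$-irrational. Then (2) has a continuous solution if and only if $\sup_{t,x}|\tau_t(x)-t\rho|<\infty$.*

This unifies results of Poincaré, Gottschalk–Hedlund [GH], Jäger–Stark [JS] and Aliste-Prieto [AP]. To my knowledge it is still the strongest result in this generality. More is known in special cases.

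- For quasiperiodically forced circle homeomorphisms, one bounded orbit implies uniform boundedness [SFGP]. Some order-preserving applications in [AJ] are also stated with one orbit. Minimal sets of almost periodically forced circle flows are described in [HY].
- A degree-one circle map without periodic points is semiconjugate to a rotation, even if it is not monotone [AK]. For quasiperiodically forced circle endomorphisms, a nontrivial rotation interval forces positive entropy [GJS].
- For torus homeomorphisms, the later factor theorems need a hypothesis on wandering domains [Ko] or a Dehn twist homotopy class [CK]. The direct analogue of the theorem for two-dimensional leaves is false [Ko].

### The main theorem

Let $G$ be any monoid, acting on $\Omega$ by continuous maps $T_g$ that commute with $\varphi$. A set is *invariant* if every element of $G$ maps it into itself. An action is *minimal* if all its orbits are dense. Let $a_g:\Omega\to\mathbb R$ be continuous functions with $a_e=0$ and
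$$a_{gk}=a_g\circ\Phi_k+a_k,\qquad\text{where }\Phi_g(x)=T_gx\odot a_g(x).$$
Then $\Phi$ is an action of $G$. Its *leaf maps* are $f_{g,y}(s)=s+a_g(y\odot s)$. System (1) corresponds to $T=T^\rho$ and $a_t=\tau_t-t\rho$. When time is $[0,\infty)$ or $\mathbb R$ we assume joint continuity. *Reversing orientation* means replacing $\varphi_s$ by $\varphi_{-s}$ and $a$ by $-a$.

**Theorem A.** *Suppose that $T$ is minimal and that, for one point $x_0$,*
$$D:=\sup_g a_g(x_0)-\inf_g a_g(x_0)<\infty .$$
*Put $r=3D+1$. Exactly one of the following holds.*

**(I) Semiconjugacy.** *There is a continuous $\gamma$ with $a_g=\gamma-\gamma\circ\Phi_g$ for all $g$.*

**(II) Horseshoe.** *After possibly reversing orientation, for every $L>r$ there is a finite set $E\subset G$ such that each $y\in\Omega$ satisfies $f_{g,y}([-r,r])\supset[r,L]$ for some $g\in E$.*

*In case (I):*

- *$\gamma$ is monotone and unique up to a constant;*
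- *$\sup_g a_g(x)-\inf_g a_g(x)=D$ for every $x$;*
- *$h(x)=x\odot\gamma(x)$ is one-to-one over a residual set, which has full measure for every $\varphi$-invariant probability measure;*
- *$\Phi$ has a unique minimal set, and is uniquely ergodic if $T$ is.*

*In case (II), $\Phi$ is not order-preserving and $\sup_g|a_g(x)|=\infty$ for some $x$. If moreover $G=\mathbb N$ or $[0,\infty)$, then $\Phi$ has positive topological entropy, and the pointwise limits $\lim_t a_t(x)/t$ include a nondegenerate interval.*

**Corollary B.** *Let $\Phi$ be as in (1), with time $\mathbb N$, $\mathbb Z$, $[0,\infty)$ or $\mathbb R$ and no order assumption. Let $\rho$ be $(\varphi,\omega)$-irrational. Suppose that $\Phi$ has a translation number, or has zero entropy, or is order-preserving. Then (2) has a continuous solution if and only if*
$$\sup_{t\ge0}|\tau_t(x_0)-t\rho|<\infty\quad\text{for one point }x_0 .$$

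The first case strictly contains the theorem of [AJ], and its boundedness hypothesis is the one-orbit hypothesis of Gottschalk and Hedlund. Order preservation, on which the proof in [AJ] rests, now appears as a conclusion about $h$.

Alternative (II) does occur: take a circle endomorphism with a nondegenerate rotation interval and an irrational $\rho$ in that interval [ALM]. Minimality of $T$ cannot be dropped, as the circle map $x\mapsto x+\frac1{10}\sin2\pi x$ with $\rho=0$ shows.

### Almost periodic maps

Let $\Omega$ now be a compact metrizable abelian group, $\alpha\in\Omega$, and $\beta:\mathbb R\to\Omega$ a nontrivial continuous homomorphism with $\mathbb Z\alpha+\beta(\mathbb R)$ dense. Put $x\odot s=x+\beta(s)$ and $\omega_n(x)=x+n\alpha$. For $\tau\in C(\Omega)$ set
$$F_\tau(x)=(x+\alpha)\odot\tau(x),\qquad \tau_n=\sum_{j=0}^{n-1}\tau\circ F_\tau^j,$$
$$\rho^-(\tau)=\sup_n\tfrac1n\min\tau_n,\qquad \rho^+(\tau)=\inf_n\tfrac1n\max\tau_n .$$
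The *rotation interval* is $I(\tau)=[\rho^-(\tau),\rho^+(\tau)]$. Let $\mathcal C$ be the set of continuous monotone functions.

For maps of this form on $\mathbb T^3$, [AJ] closes with three questions.

- (a) Is $I(\tau)$ a point whenever $0\notin I(\tau)$?
- (b) Does semiconjugacy to a minimal translation of $\mathbb T^3$ imply unique ergodicity?
- (c) Is mode-locking absent at $(\varphi,\omega)$-irrational values?

For quasiperiodically forced circle maps, (c) was proved in [BJ]. Theorem A leads to positive answers to (c) and (b).

**Theorem C.**

1. *Let $\tau\in\mathcal C$. Then $I(\tau+\varepsilon)$ is a point for all but countably many $\varepsilon$. If $\rho\in I(\tau)$ is $(\varphi,\omega)$-irrational, then $\rho^+(\tau-\varepsilon)<\rho<\rho^-(\tau+\varepsilon)$ for every $\varepsilon>0$.*
2. *Let $\Omega=\mathbb T^d$ and $\tau\in C(\Omega)$. If any continuous map semiconjugates $F_\tau$ to a minimal translation of $\mathbb T^d$, then (2) has a continuous solution for some $(\varphi,\omega)$-irrational $\rho$, and $F_\tau$ is uniquely ergodic.*

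The answer to (a) is negative, so the existence of the translation number assumed in [AJ] is a real restriction even for homeomorphisms. The injectivity hypothesis below holds for all the frequencies allowed in question (a).

**Theorem D.** *Suppose that $(n,s)\mapsto n\alpha+\beta(s)$ is injective on $\mathbb Z\times\mathbb R$. For all $p\le q$ there is $\tau\in\mathcal C$ such that $F_\tau$ is a homeomorphism and $I(\tau)=[p,q]$.*

On $\mathbb T^2$, write $\beta(s)=sb$ and lift $\alpha$ to $\mathbb R^2$. Injectivity says that the line $\alpha+\mathbb Rb$ has irrational slope and no rational point. The rotation set of $F_\tau$ is $\alpha+I(\tau)b$. Thus **every compact segment in such a line is the rotation set of a torus homeomorphism**.

Avila announced in 2014 a smooth example with a rotation set of this kind, disproving a case of the Franks–Misiurewicz conjecture (see [BCJ]). Theorem D prescribes both the line and the segment. It gives only homeomorphisms, and we make no claim for diffeomorphisms (compare [Kw]).

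## 2. Proof of Theorem A

The definitions give
$$\Phi_g(y\odot s)=T_gy\odot f_{g,y}(s),\qquad f_{gk,y}=f_{g,T_ky}\circ f_{k,y},\qquad f_{g,y}(t+s)=t+f_{g,y\odot t}(s).\tag{3}$$

### Step 1. A minimal set that meets every leaf

We begin with the classical argument of [GH]. Let $G$ act on $\Omega\times\mathbb R$ by $(x,t)\mapsto(\Phi_gx,t-a_g(x))$. The orbit closure of $(x_0,0)$ lies in $\Omega\times[-D,D]$, so it contains a minimal nonempty compact invariant set $K$.

Vertical translations commute with this action. If $K$ meets its translate by $c$, minimality implies that it is contained in that translate, and compactness gives $c=0$. So $K$ is the graph of a continuous function $\gamma_M:M\to[-D,D]$ over a minimal set $M$ of $\Phi$, and
$$a_g=\gamma_M-\gamma_M\circ\Phi_g\quad\text{on }M.$$

The map $m\mapsto m\odot\gamma_M(m)$ intertwines $\Phi|_M$ and $T$. Its image is compact and $T$-invariant, hence equals $\Omega$. Writing $y\odot c=m\odot\gamma_M(m)$, we find for each $(y,c)\in\Omega\times\mathbb R$ a number $s$ such that
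$$y\odot s\in M,\qquad s+\gamma_M(y\odot s)=c .$$
Call such an $s$ an *anchor* for $(y,c)$. It satisfies $f_{g,y}(s)=c-\gamma_M(\Phi_g(y\odot s))$, so
$$|s-c|\le D,\qquad |f_{g,y}(s)-c|\le D\quad\text{for all }g.\tag{4}$$
Using anchors for $c=p-D$ and $c=q+D$, the intermediate value theorem gives
$$f_{g,y}([p-2D,q+2D])\supset[p,q]\qquad\text{for all }g,\ y\text{ and }p\le q.\tag{5}$$

The next lemma is a variant of the continuity argument in [AJ]. Its uniqueness statement is what we need.

**Lemma 1.** *The function $\gamma_M$ has at most one monotone extension to $\Omega$. Such an extension is continuous and takes values in $[\min\gamma_M,\max\gamma_M]$.*

*Proof.* Let $u,v$ be monotone extensions and let $x_n\to x$. Suppose $v(x)<c<u(x_n)$ along a subsequence. Take anchors $s_n$ for $(x_n,c)$. Monotonicity of $u$ forces $s_n<0$. A limit point $s\le0$ of the bounded sequence $(s_n)$ is an anchor for $(x,c)$. Then $c=s+v(x\odot s)\le v(x)$, a contradiction.

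Together with the symmetric argument, this shows that $u(x_n)\to v(x)$. Hence $u=v$ and $u$ is continuous.

If $u(x)>c>\max\gamma_M$, an anchor for $(x,c)$ is positive, so $c\ge u(x)$, a contradiction. The lower bound is symmetric. ∎

### Step 2. If $a$ is bounded on $G\times\Omega$, then (I) holds

Following the idea of upper and lower maps for circle endomorphisms (see [ALM]), define the bounded functions
$$\gamma^+(x)=\sup_g\,\sup_{s\le0}f_{g,x}(s),\qquad \gamma^-(x)=\inf_g\,\inf_{s\ge0}f_{g,x}(s).$$
The first is lower semicontinuous and the second is upper semicontinuous. By (3),
$$t+\gamma^+(x\odot t)=\sup_g\sup_{s\le t}f_{g,x}(s),$$
so $\gamma^+$ is monotone. Likewise $\gamma^-$ is monotone.

The map $f_{k,x}$ is continuous and at bounded distance from the identity. The image of $(-\infty,0]$ therefore contains $(-\infty,a_k(x)]$. Hence
$$a_k(x)+\gamma^+(\Phi_kx)=\sup_g\sup_{s\le a_k(x)}f_{g,T_kx}(s)\le\sup_g\sup_{s\le0}f_{gk,x}(s)\le\gamma^+(x).$$
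With the symmetric inequality, this gives
$$\gamma^--\gamma^-\circ\Phi_k\ \le\ a_k\ \le\ \gamma^+-\gamma^+\circ\Phi_k.\tag{6}$$

On $M$, the function $\gamma^+-\gamma_M$ is lower semicontinuous and, by (6), does not increase along orbits. Its sublevel sets are closed and invariant, so it is constant. Similarly $\gamma^--\gamma_M$ is constant on $M$.

Thus, up to additive constants, $\gamma^+$ and $\gamma^-$ are both monotone extensions of $\gamma_M$. By Lemma 1 these extensions are the same continuous function $\gamma$. Both inequalities in (6) are then equalities, which proves (I).

### Step 3. If $a$ is unbounded on $G\times\Omega$, then (II) holds

After reversing orientation, assume that $a$ is unbounded above. Given $L>r$, choose $k$ such that the open set $U=\{a_k>L+2D\}$ is nonempty. By minimality and compactness there is a finite $E_0\subset G$ with $\bigcup_{j\in E_0}T_j^{-1}U=\Omega$.

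Given $y$, choose $j\in E_0$ with $z=T_jy\in U$. By (5), $f_{j,y}([-r,r])\supset[-D,D]$. The interval $f_{k,z}([-D,D])$ contains a point $\le D$, by (4), and the point $a_k(z)$. So it contains $[D,L+2D]$. Applying (5) once more,
$$f_{ikj,y}([-r,r])\supset[3D,L]\supset[r,L]\qquad\text{for every }i\in G.$$
This proves (II) with $E=kE_0$. If $G=\mathbb N$ or $[0,\infty)$, we instead take $i=\max E_0-j$. Then $E$ consists of the single element $N=k+\max E_0$.

### Step 4. Consequences of (II)

Take $L=8r$ and any sequence $\ell_n\in[2r,7r]$. Put $S_n=\ell_1+\dots+\ell_n$ and $I_n=[S_n-r,S_n+r]$, with $S_0=0$. Fix $y_0\in\Omega$.

Inductively, apply (II) to the point $y_{n-1}\odot S_{n-1}$ to obtain $g_n\in E$, and put $y_n=T_{g_n}y_{n-1}$. By (3), $f_{g_n,y_{n-1}}(I_{n-1})\supset I_n$. By compactness, some $s\in I_0$ satisfies $f_{g_n\cdots g_1,y_0}(s)\in I_n$ for all $n$. The point $x=y_0\odot s$ then satisfies
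$$|a_{g_n\cdots g_1}(x)-S_n|\le2r\qquad\text{for all }n.$$
Its deviations are unbounded, so (I) and (II) exclude each other.

Order preservation is also excluded. Indeed, an anchor $s$ for $(y,D)$ is nonnegative, so order preservation and (4) would give $a_g(y)\le f_{g,y}(s)\le2D$ for all $g,y$.

Now let $G=\mathbb N$ or $[0,\infty)$ and $E=\{N\}$. Constant sequences $(\ell_n)$ realize every number in $[2r/N,7r/N]$ as $\lim a_t(x)/t$. Moreover,
$$|a_N(\Phi_N^{n-1}x)-\ell_n|\le2r.$$
Taking $\ell_n\in\{2r,7r\}$, we see that $\Phi_N$ realizes every itinerary through the disjoint compact sets $\{a_N\le4r\}$ and $\{a_N\ge5r\}$. Hence $h_{\rm top}(\Phi_N)\ge\log2$.

### Step 5. Consequences of (I)

In case (I), $a$ is bounded. Let $\gamma$ be the monotone solution from Step 2. Then $h\circ\Phi_g=T_g\circ h$ and $h^{-1}(y)=y\odot J_y$, where
$$J_y=\{s:s+\gamma(y\odot s)=0\}$$
is a nonempty compact interval. The sets $Z_\varepsilon=\{y:|J_y|\ge\varepsilon\}$ are closed. Put $Z=\bigcup_nZ_{1/n}$.

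For fixed $y$, the intervals $t+J_{y\odot t}$ are the level sets of $s\mapsto s+\gamma(y\odot s)$. They are pairwise disjoint, so
$$\{t:y\odot t\in Z\}\text{ is countable for every }y.\tag{7}$$
Consequently each $Z_\varepsilon$ has empty interior, and $Z$ is meagre. By Fubini's theorem, $Z$ is null for every $\varphi$-invariant probability measure. Over $\Omega\setminus Z$ the closed map $h$ is one-to-one, hence a homeomorphism.

Every nonempty compact $\Phi$-invariant set is mapped onto $\Omega$ by $h$, so it contains $h^{-1}(\Omega\setminus Z)$. Therefore $M$ is the only minimal set, and every orbit closure contains it. Continuous invariant functions are then constant, which gives uniqueness of $\gamma$. By Lemma 1, for every $x$,
$$\sup_ga_g(x)-\inf_ga_g(x)=\max\gamma_M-\min\gamma_M .$$
Taking $x=x_0$ shows that this number is $D$.

Finally, suppose that $T$ has a unique invariant probability measure $m$. It is $\varphi$-invariant, because $\varphi$ commutes with $T$. Thus $m(Z)=0$, and there is exactly one probability measure $\mu$ with $h_*\mu=m$. Each $(\Phi_g)_*\mu$ projects to $m$, and so does every $\Phi$-invariant probability measure. Hence $\mu$ is the unique $\Phi$-invariant probability measure. This proves Theorem A. ∎

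**Proof of Corollary B.** Necessity is clear. For sufficiency, apply Theorem A to the monoid of nonnegative times. A minimal $\mathbb Z$- or $\mathbb R$-action is also minimal in forward time, since forward limit sets are invariant. Each of the three alternative hypotheses excludes (II), so (2) holds for $t\ge0$. In the invertible case it extends to negative times by $a_{-t}=-a_t\circ\Phi_{-t}$. ∎

## 3. Proof of Theorem C

We use the following standard facts.

- By sub- and superadditivity, the infimum and supremum defining $\rho^\pm$ are limits.
- These limits are the extreme values of $\int\tau\,d\mu$ over $F_\tau$-invariant probability measures.
- In the uniform norm, $\rho^+$ is upper semicontinuous and $\rho^-$ is lower semicontinuous.
- If $\sigma\le\tau$ belong to $\mathcal C$, then $\sigma_n\le\tau_n$ by induction. Hence $\rho^\pm(\sigma)\le\rho^\pm(\tau)$.

Strict inequalities between functions are meant pointwise. The next lemma compares a system with its small translates, a device familiar from almost periodic homogenization.

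**Lemma 2.** *If $\sigma<\tau$ belong to $\mathcal C$, there is a constant $C$ with $\max\sigma_n\le\min\tau_n+C$ for all $n$. In particular, $\rho^+(\sigma)\le\rho^-(\tau)$.*

*Proof.* Choose an open neighbourhood $V$ of $0$ such that $\sigma(\cdot+z)\le\tau$ for $z\in V$. Then $\sigma_n(\cdot+z)\le\tau_n$ for all $n$ and all $z\in V$.

Finitely many sets $k\alpha+\beta(s)+V$ cover $\Omega$. By translating this cover, we may assume that all these pairs satisfy $k\ge0$ and $s\le-k\|\tau\|$. Given $x,y$, write $y=x'+z$ with $x'=(x+k\alpha)\odot s$ and $z\in V$. Since $\tau_k(x)\ge s$ and $\tau_n$ is monotone,
$$\tau_n(x)+k\|\tau\|\ \ge\ \tau_{n+k}(x)\ \ge\ s+\tau_n(x')\ \ge\ s+\sigma_n(y).$$
There are only finitely many pairs $(k,s)$, so the lemma follows. ∎

**Part 1.** By Lemma 2, the intervals $I(\tau+\varepsilon)$ have disjoint interiors. Only countably many can be nondegenerate.

Let $\rho\in I(\tau)$ be $(\varphi,\omega)$-irrational, and suppose that $\rho^-(\tau+2\varepsilon)\le\rho$ for some $\varepsilon>0$. By Lemma 2, $\rho^+(\tau)=\rho=\rho^-(\tau+2\varepsilon)$. For $\sigma=\tau+\varepsilon$, two more applications give
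$$n\rho-C\le\max\tau_n-C\le\sigma_n\le\min(\tau+2\varepsilon)_n+C\le n\rho+C.$$
Theorem A provides a continuous monotone $\gamma$ with $\sigma-\rho=\gamma-\gamma\circ F_\sigma$. Let $h$ be the corresponding semiconjugacy to $T=T_1^\rho$.

Put $F'=F_{\tau+2\varepsilon}$, so that $F'x=F_\sigma x\odot\varepsilon$. Then
$$\delta:=\varepsilon+\gamma\circ F'-\gamma\circ F_\sigma\ge0,\qquad \tau+2\varepsilon-\rho=\delta+\gamma-\gamma\circ F'.$$
Some $F'$-invariant probability measure $\mu$ has $\int(\tau+2\varepsilon)\,d\mu=\rho$. Hence $\delta=0$ on $X=\operatorname{supp}\mu$. For $x\in X$ this implies
$$h(F'x)=h(F_\sigma x)=Th(x),\qquad Th(x)\in Z_\varepsilon .$$
The first relation makes $h(X)$ invariant under $T$, so $h(X)=\Omega$. The second then gives $Z_\varepsilon=\Omega$, contradicting (7). The inequality for $\tau-\varepsilon$ follows by reversing orientation.

**Part 2.** Write $\beta(s)=sb$ and lift $\alpha$ to $\mathbb R^d$. A lift of the given semiconjugacy has the form $x\mapsto Ax+\eta(x)$, with $A$ an integer matrix and $\eta$ periodic. By connectedness,
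$$A(\alpha+\tau b)+\eta\circ F_\tau-\eta=v,$$
where the constant $v$ is a lift of the minimal translation vector.

Integrating against an invariant probability measure gives $v=A(\alpha+\rho b)$ for some $\rho$. If $A$ were singular, a nonzero integer vector would be orthogonal to $v$, contradicting minimality. So $A$ is invertible over $\mathbb Q$. Hence $\alpha+\rho b$ also defines a minimal translation, and
$$(\tau_n-n\rho)b=A^{-1}(\eta-\eta\circ F_\tau^n)$$
is uniformly bounded. Case (I) of Theorem A applies. Minimal translations are uniquely ergodic, so $F_\tau$ is too. ∎

## 4. Proof of Theorem D

We construct pairs $u<v$ that are uniformly close to each other, but whose rotation intervals are close to $p$ and $q$ respectively.

For a character $\chi:\Omega\to\mathbb R/\mathbb Z$, write $\chi(\beta(s))=\lambda_\chi s$. By injectivity and Pontryagin duality,
$$\text{the pairs }(\chi(\alpha),\lambda_\chi)\text{ are dense in }(\mathbb R/\mathbb Z)\times\mathbb R.\tag{8}$$

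For $0<c<1$, let $\mathcal C_c\subset\mathcal C$ consist of the continuous $\tau$ for which $s\mapsto(1-c)s+\tau(x\odot s)$ is nondecreasing for every $x$. The classes $\mathcal C$ and $\mathcal C_c$ are closed under maxima, minima and addition of constants.

If all the maps $s\mapsto s+\tau(x\odot s)$ are strictly increasing, then $F_\tau$ is a continuous bijection and hence a homeomorphism. This applies to every $\tau\in\mathcal C_c$.

**Lemma 3 (tuning).** *Let $u<v$ belong to $\mathcal C$, let $\rho^+(u)<t<\rho^-(v)$, and let $\eta>0$. There is $\tau\in\mathcal C$ with $u<\tau<v$ and $I(\tau)\subset(t-\eta,t+\eta)$.*

*Proof.* Add a small positive constant to $u$ and subtract one from $v$. By Theorem C and semicontinuity, we may then assume that $I(u)=\{\rho_u\}$ and $I(v)=\{\rho_v\}$ with $\rho_u<t<\rho_v$. It now suffices to obtain $u\le\tau\le v$.

Write $t=\theta\rho_v+(1-\theta)\rho_u$ and put $W=\max(\|u\|,\|v\|)$. Choose $0<\delta<\min(\theta,1-\theta)$ with $4W\delta<\eta$. Choose a Lipschitz function $\psi$ on $\mathbb R/\mathbb Z$ equal to $W$ on $[0,\theta-\delta]$ and to $-W$ on $[\theta,1-\delta]$.

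For a large integer $S$, use (8) to choose $\chi$ with $(\chi(\alpha),\lambda_\chi)$ close to $(1/S,0)$, and set
$$\tau=\max\{u,\min\{v,\psi\circ\chi\}\}.$$
If the approximation is close enough, then $\psi\circ\chi\in\mathcal C$, so $\tau\in\mathcal C$. Since $\|\tau\|\le W$, we can also ensure that $\chi(F_\tau^nx)$ is within $1/S$ of $\chi(x)+n/S$ for all $x$ and $0\le n\le S$.

Among the first $S$ steps of any orbit, $(\theta-\delta)S+O(1)$ then follow $F_v$, in at most two consecutive runs. Similarly, $(1-\theta-\delta)S+O(1)$ follow $F_u$, in at most two runs. Since $u_n/n\to\rho_u$ and $v_n/n\to\rho_v$ uniformly,
$$\|\tau_S/S-t\|\le4W\delta+o(1)\qquad(S\to\infty).$$
This proves the lemma. ∎

Call a pair $u<v$ in $\mathcal C$ *admissible* if $\rho^+(u)<p$ and $\rho^-(v)>q$.

**Lemma 4 (squeezing).** *If $(u,v)$ is admissible, there is $c>0$ with the following property. For every sufficiently small $\varepsilon>0$ there is $\tau\in\mathcal C_c$ such that $u\le\tau<\tau+\varepsilon\le v$ and $(\tau,\tau+\varepsilon)$ is admissible.*

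The function $\tau$ will equal $v$ except near long, sparse orbit segments of $F_u$. These segments block the orbits of $F_\tau$, while the orbits of $F_{\tau+\varepsilon}$ cross them with bounded delay.

*Proof.* **Constants.** Every $\sigma\in\mathcal C$ is the uniform limit, as $c\to0$, of
$$\frac{1-c}{c}\int_0^c\sigma(x\odot s)\,ds.$$
This function lies in $\mathcal C_c$ and is uniformly Lipschitz along leaves. By semicontinuity, we may replace $(u,v)$ by an admissible pair of such functions lying strictly between the original ones. It then suffices to obtain $u\le\tau\le v$.

Put $w=\min(v-u)>0$ and $W=1+\max(\|u\|,\|v\|)$. Let $\Lambda\ge1$ be a common Lipschitz constant of the maps $s\mapsto s+u(x\odot s)$. Fix $c\in(0,\frac12]$ with
$$u,v\in\mathcal C_c,\qquad 5Wc\Lambda\le w.$$
Let $0<\varepsilon<1$ and $\delta=\varepsilon/(2\Lambda)$. Fix a positive integer $m$ with $\rho^+(u)+(2W+2)/m<p$. Finally, let $S$ be a large integer, to be chosen last, and put $L=mS$.

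**Construction.** By (8), there are characters $\chi_1,\chi_2$ such that $1/(2S)\le\lambda_{\chi_2}\le1/S$ and $\chi_1(n\alpha+\beta(s))$ is within $1/(10S)$ of $n/S$ for $|n|,|s|\le2S$. With $|\cdot|$ denoting distance to $0$ in $\mathbb R/\mathbb Z$, set
$$\Sigma=\{\chi_2=0,\ |\chi_1|\le1/S\},\qquad \Sigma'=\{\chi_2=0,\ |\chi_1|<2/S\}.$$
A *visit* of $x$ to a set is a pair $(n,s)$ such that $(x+n\alpha)\odot s$ lies in that set. For every $x$:

$(*)$ Each box $\{k,\dots,k+S-1\}\times[t,t+2S]$ contains at least one visit to $\Sigma$ and at most $15$ visits to $\Sigma'$.

Indeed, for each $n$ the equation $\chi_2=0$ has between one and three solutions $s$ in the box. For at least one $n$ we have $|\chi_1|\le1/S$ on the whole row, and at most five rows meet $\{|\chi_1|<2/S\}$.

Put
$$K=\bigcup_{0\le j<L}F_u^j\Sigma,\qquad K'=\bigcup_{0\le j<L}F_u^j\Sigma',\qquad U=K'\odot(-\delta,\delta).$$
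Any point close to $\Sigma$ can be moved into $\Sigma'$ by a short slide along its leaf. So $\Sigma'\odot(-\delta\Lambda^{-L},\delta\Lambda^{-L})$ is a neighbourhood of $\Sigma$. Since $F_u$ is a homeomorphism, $U$ is a neighbourhood of the compact set $K$.

Choose a continuous $\pi\ge0$ equal to $0$ on $K$ and to $2W$ outside $U$. Define
$$\tau(y)=\min\Big\{v(y),\ \min_{s\ge0}\big[(1-c)s+(u+\pi)(y\odot s)\big]\Big\}.$$
The inner minimum can be restricted to a fixed compact range of $s$, so it is continuous. It belongs to $\mathcal C_c$: its value at $y\odot t$, plus $(1-c)t$, is the minimum of the same bracket over $s\ge t$. Thus $\tau\in\mathcal C_c$. Since $u\in\mathcal C_c$, we have $u\le\tau\le v$, and $\tau=u$ on $K$.

If $\tau(y)<v(y)$, a minimizing $s$ satisfies
$$0\le s\le4W,\qquad y\odot s\in U,\qquad \tau(y)\ge(1-c)s+u(y\odot s).\tag{9}$$

**The bound $\rho^+(\tau)<p$.** By $(*)$, any $x$ has a visit $(n,s)$ to $\Sigma$ with $0\le n<S$ and $WS\le s\le(W+2)S$. In particular, $\tau_n(x)\le s$. Starting on $\Sigma$, the orbits of $F_\tau$ and $F_u$ agree for $L$ steps. Monotonicity gives $\tau_{n+L}(x)\le s+\max u_L$. Hence
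$$\rho^+(\tau)\le\frac{\max\tau_L}{L}\le\frac{\max u_L}{L}+\frac{2W+2}{m}<p$$
for large $S$.

**The bound $\rho^-(\tau+\varepsilon)>q$.** Fix $x$. At time $n$, use the coordinate $t\mapsto(x+n\alpha)\odot t$. In these coordinates $F_u$ acts by
$$A_n(t)=t+u((x+n\alpha)\odot t).$$
The map $A_n$ is $\Lambda$-Lipschitz, and $A_n(t)-ct$ is nondecreasing.

Let $y_n=(\tau+\varepsilon)_n(x)$ be the coordinate of $F_{\tau+\varepsilon}^nx$. Call $n\in[0,L)$ *slow* if $\tau<v$ at this point. We claim that the number of slow times is bounded independently of $x$ and $S$.

Each visit $(k,s)$ of $x$ to $\Sigma'$ starts a *barrier*, defined by $z_k=s$ and $z_{n+1}=A_n(z_n)$. It is *alive* for $k\le n<k+L$. The coordinates of points of $K'$ at time $n$ are exactly the positions of the barriers alive at that time.

Put $d_n=z_n-y_n$. Retain only the barriers that are alive with $|d_n|\le5W$ at some time $n\in[0,L)$. Their starting visits satisfy $|k|\le L$ and $|s|\le7WL$. By $(*)$, their number is at most a constant $Q$ depending only on $m$ and $W$.

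Say that a retained barrier is *ahead* at time $n$ if it is alive and $d_n>-\delta$. Since $y_{n+1}\ge A_n(y_n)+\varepsilon$,
$$d_n\le0\ \Longrightarrow\ d_{n+1}\le-\varepsilon<-\delta.\tag{10}$$
So the times at which a given barrier is ahead form an interval. We can therefore split $[0,L)$ into at most $2Q+1$ intervals, on each of which the set of barriers ahead is constant.

Let $P$ be one of these intervals and let $n\in P$ be slow. Take $s$ from (9). Some live barrier is within $\delta$ of $y_n+s$, and it is retained and ahead. Let $z$ be the leftmost barrier ahead. It remains leftmost throughout $P$, because the maps $A_n$ are increasing. For this barrier $d_n<s+\delta\le5W$, and
$$\begin{aligned}
y_{n+1}&\ge A_n(y_n+s)-cs+\varepsilon\\
&\ge A_n(z_n-\delta)-c(d_n-\delta)+\varepsilon\\
&\ge z_{n+1}-cd_n+\varepsilon/2 .
\end{aligned}$$
Thus every slow $n\in P$ satisfies
$$d_n\le5W,\qquad d_{n+1}\le cd_n-\varepsilon/2.\tag{11}$$

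Suppose that $n$ is slow and $n+1\in P$ is not. Then $y_{n+2}\ge A_{n+1}(y_{n+1})+w+\varepsilon$. On the other hand, (11) and the choice of $c$ give
$$z_{n+2}\le A_{n+1}(y_{n+1}+5Wc)\le A_{n+1}(y_{n+1})+w.$$
So $d_{n+2}\le-\varepsilon$, and $n+2\notin P$. The slow times in $P$ are therefore consecutive.

At each of them except possibly the last, $d_n>0$ by (10), and so $d_{n+1}\le d_n-\varepsilon/2$ by (11). Hence $P$ contains at most $10W/\varepsilon+2$ slow times. This proves the claim.

Between slow times the orbit follows $F_{v+\varepsilon}$. Fix $q'$ with $q<q'<\rho^-(v)$. There is a constant $C'$ with $(v+\varepsilon)_n\ge v_n\ge nq'-C'$ for all $n$. Summing over the boundedly many runs and slow steps gives
$$(\tau+\varepsilon)_L(x)\ge Lq'-C'',$$
with $C''$ independent of $x$ and $S$. For large $S$ we obtain $\rho^-(\tau+\varepsilon)\ge q'-C''/L>q$. ∎

**Proof of Theorem D.** Start with the admissible pair of constants $u^{(0)}=p-1$ and $v^{(0)}=q+1$. At stage $k$, apply Lemma 3 twice to find an admissible pair $(u,v)$ between $u^{(k-1)}$ and $v^{(k-1)}$ with
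$$\rho^-(u)>p-1/k,\qquad \rho^+(v)<q+1/k.$$
Lemma 4 then gives an admissible pair $(u^{(k)},v^{(k)})$ between $u$ and $v$ with
$$u^{(k)}\in\mathcal C_{c_k},\qquad v^{(k)}=u^{(k)}+\varepsilon_k,\qquad \varepsilon_k<c_k/k.$$
The last condition can be met because $c$ does not depend on $\varepsilon$ in Lemma 4.

The pairs are nested. Both sequences converge uniformly to some $\tau\in\mathcal C$ with $u^{(k)}\le\tau\le v^{(k)}$ for all $k$. For $s\ge1/k$,
$$s+\tau(x\odot s)-\tau(x)\ge c_ks-\varepsilon_k>0.$$
The leaf maps are thus strictly increasing, and $F_\tau$ is a homeomorphism.

Comparison gives $\rho^-(\tau)\ge p-1/k$ for every $k$. Lower semicontinuity gives $\rho^-(\tau)\le\liminf\rho^-(u^{(k)})\le p$. So $\rho^-(\tau)=p$, and symmetrically $\rho^+(\tau)=q$. ∎

**Remark.** For special frequencies, question (a) also has a negative answer within the differential equations that motivated it. Let $e=(1,\alpha_1)$ and $\kappa>0$, with $1,\alpha_1,\kappa,\kappa\alpha_1$ rationally independent. On $\mathbb T^2$ put $B(z)=(\sin^2\pi z_1+\sin^2\pi z_2)^{3/4}$, and consider the positive $C^1$ quasiperiodic equations
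$$x'=\kappa^{-1}\big(1+B(\zeta+(\kappa x-t)e)\big),\qquad \zeta\in\mathbb T^2.$$
The variable $z=\zeta+(\kappa x-t)e$ follows the classical Stepanoff flow $z'=B(z)e$. This flow preserves the point mass at $0$ and the finite measure $B^{-1}dz$. The corresponding mean speeds of $x$ are $\kappa^{-1}$ and $\kappa^{-1}\big(1+1/\!\int B^{-1}\big)$, which are different.
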